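\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}

\title[Condensation on a domain wall]{Bose--Einstein condensation on a domain wall in a three-dimensional quantum solid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the checkerboard solid of hard-core bosons on $\Z^d$, $d\ge3$, that is, the spin-$\frac12$ XXZ antiferromagnet with anisotropy $\Delta>1$. For every $\Delta>1$ we construct a ground state with a localized domain wall and show that the solid has no condensate. For $\Delta$ close to $1$ we prove that the wall carries a Bose--Einstein condensate, as predicted by Burovski, Kozik, Kuklov, Prokof'ev and Svistunov.
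\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper shows that a domain wall in a quantum crystal can carry a Bose--Einstein condensate although the crystal on its two sides has none. The model is the spin-$\frac12$ antiferromagnet on $\Z^d$ with nearest-neighbour Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_{xy}\big(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y\big)=-\sum_{xy}n_x\cdot Jn_y ,
\end{equation}
where $J=\diag(1,1,\Delta)$ and $n_x=(-1)^{x_1+\dots+x_d}S_x$ is the staggered spin. In terms of the hard-core boson operators $b_x=n^1_x-in^2_x$,
\[
H=-\frac12\sum_{xy}(b_x^*b_y+b_y^*b_x)+\Delta\sum_{xy}\Big(b_x^*b_x-\frac12\Big)\Big(b_y^*b_y-\frac12\Big).
\]
Thus order in $n^3$ describes a checkerboard solid, and order in $n^\perp:=(n^1,n^2)$ describes a condensate. A \emph{ground state} is a state $\omega$ of the infinite system with $\omega(A^*[H,A])\ge0$ for every local operator $A$.

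We write $x=(z,a)\in\Z^{d-1}\times\Z$, call $a$ the layer of $x$, and call the first $d-1$ directions horizontal. For a finite interval $I\subset\Z$ set
\[
M_{z,I}:=\frac1{|I|}\sum_{a\in I}n_{(z,a)},\qquad
\Var_\omega(M_{z,I}):=\sum_{\alpha=1}^3\Big(\omega\big((M^\alpha_{z,I})^2\big)-\omega(M^\alpha_{z,I})^2\Big).
\]

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\Delta>1$. There is a ground state $\omega$ such that $m(a):=\omega(n_{(z,a)})\in\R^3$ does not depend on $z$, and
\begin{itemize}
\item[$(i)$] $m^3(a)\ge\frac1{20}$ and $m^3(-a)\le-\frac1{20}$ for all sufficiently large $a$;
\item[$(ii)$] $\Var_\omega(M_{z,I})\le C/|I|$ for all $z$ and $I$, with $C=C(d,\Delta)$;
\item[$(iii)$] $m^\perp(a)\to0$ as $|a|\to\infty$.
\end{itemize}
Moreover, there are $\Delta_0>1$ and $c>0$, depending only on $d$, such that
\begin{itemize}
\item[$(iv)$] if $\Delta<\Delta_0$, then $|m^\perp(a)|\ge\frac1{10}$ on at least $c(\Delta-1)^{-1/2}$ consecutive layers.
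\end{itemize}
\end{theorem}

By $(i)$ and $(ii)$, the two checkerboard patterns occupy the two sides of a wall that stays at a finite height. In particular $\omega$ is not a mixture of periodic states. In the language of off-diagonal long-range order, $(ii)$--$(iv)$ give the following.

\begin{corollary}\label{cor:odlro}
Let $1<\Delta<\Delta_0$, and let $a$ be one of the layers in Theorem~\ref{thm:main}$(iv)$. Then
\[
\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\omega(b_x^*b_y)\ge\frac1{100}
\qquad\text{for every finite nonempty }\Lambda\subset\Z^{d-1}\times\{a\},
\]
while the same quantity tends to zero for $\Lambda=\{-r,\dots,r\}^d$ as $r\to\infty$.
\end{corollary}

Part $(iii)$ rests on a statement about the bulk, which says that the checkerboard solid is never a supersolid. Let $\cE(\eta)$ be the ground state energy per site of $H-\eta\sum_xn^1_x$ in the thermodynamic limit. It is an even concave function, and $-\cE'(0^+)$ is the spontaneous condensate amplitude.

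\begin{theorem}\label{thm:bulk}
For every $d\ge1$ and every $\Delta>1$ we have $\cE'(0^+)=0$.
\end{theorem}

\subsection{A short account of quantum interfaces}

Burovski, Kozik, Kuklov, Prokof'ev and Svistunov \cite{BKKPS} proposed the checkerboard solid as the simplest example of an insulating crystal with superfluid interfaces. Their motivation was the possible superfluidity of grain boundaries in solid helium. They argued that near $\Delta=1$ the N\'eel vector should turn slowly through the plane $\{n^3=0\}$ instead of vanishing, so that the wall breaks the $U(1)$ symmetry. Their simulations, and those of \cite{SCPS} for the Hamiltonian \eqref{eq:H}, found in $d=3$ a superfluid wall that is smooth and that becomes insulating at stronger repulsion. Smoothness agrees with the older prediction of Fisher and Weeks \cite{FW} that interfaces of three-dimensional quantum crystals do not roughen at zero temperature.

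On the rigorous side, N\'eel order in \eqref{eq:H} for $d\ge3$ and $\Delta\ge1$ goes back to \cite{DLS,KLS,KK}. Borgs, Chayes and Fr\"ohlich \cite{BCF} constructed interface states for small quantum perturbations of classical models in $d\ge3$, a regime that here means large $\Delta$. Datta and Kennedy \cite{DK} showed that for $d=1$ and large $\Delta$ the interface is unstable. The XXZ \emph{ferromagnet} is frustration free, and it has explicit interface ground states separating the empty lattice from the full one, some of which break the $U(1)$ symmetry; see \cite{ASW} and the review \cite{Na}. No such formulas are available for \eqref{eq:H}. As far as we know, there was no construction of a domain wall for \eqref{eq:H} outside the perturbative regime, and no proof of condensation on a wall for any $\Delta$.

For classical models, reflection positivity parallel to an interface was used by Shlosman and Vignaud \cite{SV}. The closest work to ours is the recent proof by Jiang and Lang \cite{JL} that the Ising model has no roughening transition in $d\ge4$. They work in an antiperiodic slab, apply a horizontal infrared bound to vertical columns, and select a state at a point of differentiability of the free energy. Proposition~\ref{prop:slab}$(b)$ below is a ground state version of that argument. They conclude with correlation inequalities and the classification of the translation-invariant Ising states. We have neither tool here.

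We prove condensation, that is, the breaking of $U(1)$. We do not study the superfluid stiffness or the transition to an insulating wall, and our $\Delta_0$ is not explicit.

\subsection{Outline of the proof}

In Section~\ref{sec:slab} we force a wall into a slab by a twisted boundary condition. A slowly rotating competitor shows that the wall costs $O(\sqrt{\Delta-1})$ per unit area. Gaussian domination turns this into the estimate
\begin{equation}\label{eq:intro}
\sum_a|m(a+1)-m(a)|^2\le C\sqrt{\Delta-1},
\end{equation}
uniformly in the height of the slab. We also bound the variance of $M_{z,I}$.

In Section~\ref{sec:neel} we show that every state of nearly minimal energy density has N\'eel order on long scales. Together with the variance bound, this prevents $m$ from being small on many consecutive layers. For $\Delta$ near $1$, \eqref{eq:intro} then keeps $|m|$ away from zero on \emph{every} layer. Since the twist makes $m^3$ change sign, $m^\perp$ must be large somewhere.

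Section~\ref{sec:bulk} proves Theorem~\ref{thm:bulk}. In a random-cluster representation, a bulk condensate would produce an infinite cluster with a positive density of cut points. We rule this out by combining the Burton--Keane argument with an operator inequality. In Section~\ref{sec:wall} we locate the wall and pass to infinite volume. Two known results are recalled in the appendix.

\section{Preliminaries and notation}

The letter $C$ denotes constants that depend only on $d$ and on an upper bound for $\Delta$. A \emph{torus} is a graph $T=\prod_{i=1}^d\Z/L_i\Z$ with all $L_i\ge4$ even, and $H_T$ is the operator \eqref{eq:H} on $T$. The unit vectors of $\Z^d$ are $u_1,\dots,u_d$, and edges are oriented as $e=(x,x+u_i)$. We write $E(K)$ for the lowest eigenvalue of an operator $K$.

Attach to each edge a diagonal $3\times3$ matrix $O_e$ with diagonal entries $\pm1$ and a vector $h_e\in\R^3$. Attach to each site a field $\lambda_x\in\R^3$. Set
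\begin{equation}\label{eq:K}
K(O,h,\lambda):=\sum_{e=(x,y)}\Big(-n_x\cdot JO_en_y-h_e\cdot J(n_x-O_en_y)+\frac12h_e\cdot Jh_e\Big)-\sum_x\lambda_x\cdot n_x .
\end{equation}
An edge is \emph{trivial} if $(O_e,h_e)=(1,0)$, so that $K(1,0,0)=H_T$. We need the following form of Gaussian domination \cite{DLS,FILS,KLS}, whose proof is recalled in the appendix.

\begin{lemma}\label{lem:GD}
Let $\mathcal D\subset\{1,\dots,d\}$. Suppose that $\lambda_x$, and the data $(O_e,h_e)$ on the edges with direction outside $\mathcal D$, do not depend on the coordinates $x_i$ with $i\in\mathcal D$. Then making all edges with direction in $\mathcal D$ trivial does not increase $E(K(O,h,\lambda))$.
\end{lemma}

We also note that if $|\lambda_x|\le1$ and $B=\sum_xf_xn^\alpha_x$ with $f$ real, then
\begin{equation}\label{eq:dc}
\big\|[B,[K(O,0,\lambda),B]]\big\|\le C\sum_xf_x^2 ,
\end{equation}
because each term of \eqref{eq:K} involves at most two sites.

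\section{Ground states in a twisted slab}\label{sec:slab}

Let $d\ge3$, $\Delta>1$ and $T_{L,N}:=(\Z/L\Z)^{d-1}\times\Z/N\Z$. Let $R:=\diag(-1,1,-1)$, the rotation by $\pi$ about the second axis. Put $O_e=R$ on the edges from layer $N-1$ to layer $0$, and $O_e=1$ elsewhere. For a field $\lambda=(\lambda_0,\dots,\lambda_{N-1})$ depending only on the layer, define $H^R_\lambda:=K(O,0,\lambda)$.

We extend the spins to all layers $a\in\Z$ by
\begin{equation}\label{eq:unfold}
n_{(z,a+N)}:=R\,n_{(z,a)} .
\end{equation}
Here $N$ is even and $R$ is a rotation commuting with $J$. Hence any $N$ consecutive layers form a copy of the usual spin system, and $H^R_0$ is the sum of $-n_x\cdot Jn_y$ over one period. So the twist is invisible in any set of fewer than $N$ consecutive layers.

Set $w:=\lceil(\Delta-1)^{-1/2}\rceil$. From now on $N\ge4$ is even and larger than $w$.

\begin{proposition}\label{prop:slab}
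For each such $N$ there are an even $L\ge N$, a field with $\sum_a|\lambda_a|\le1/N$, and a ground state $\rho_N$ of $H^R_\lambda$ on $T_{L,N}$ such that $m_N(a):=\rho_N(n_{(z,a)})$ does not depend on $z$ and the following hold.
\begin{itemize}
\item[$(a)$] $\sum_{a=0}^{N-1}|m_N(a+1)-m_N(a)|^2\le C\sqrt{\Delta-1}$.
\item[$(b)$] $\Var_{\rho_N}(M_{z,I})\le C/|I|$ whenever $|I|\le N$.
\item[$(c)$] Let $4\le W<N$ be even. The restriction of $\rho_N$ to any $W$ consecutive layers, viewed as a state on $T_{L,W}$, has energy at most $E(H_{T_{L,W}})+CL^{d-1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\rho=\rho_{L,\lambda}$ be the normalized trace on the ground space of $H^R_\lambda$, where $\sum_a|\lambda_a|\le1/N$. A horizontal unit translation composed with time reversal ($S_x\mapsto-S_x$) is an antiunitary symmetry of $H^R_\lambda$ that sends $n_x$ to $n_{x+u_i}$. So $m_N(a)$ and the variance in $(b)$ do not depend on $z$. We prove $(a)$ and $(c)$ for all $L$ and $\lambda$, and then choose these so that $(b)$ holds.

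\step{1}{Proof of $(a)$.}
Conjugate $H^R_0$ by the unitary that rotates the spins of layer $a\in\{0,\dots,N-1\}$ about the second axis by the angle $\pm\pi\min\{a,w\}/w$. For either sign this removes the twist. The resulting operators $H_\pm$ differ from $H_{T_{L,N}}$ only on the edges within layers $0,\dots,w$.

Write $J=1+(J-1)$. The part containing $J-1$ changes by at most $C(\Delta-1)$ per edge. The isotropic part changes only on vertical edges. After averaging over the two signs, it changes there by at most $C(1-\cos(\pi/w))$ per edge. Testing $\frac12(H_++H_-)$ on a ground state of $H_{T_{L,N}}$ gives
\[
E(H^R_0)-E(H_{T_{L,N}})\le C\big(w^{-1}+(\Delta-1)w\big)L^{d-1}\le C\sqrt{\Delta-1}\,L^{d-1}.
\]
Since $\rho(H^R_0)\le E(H^R_0)+L^{d-1}/N$ and $1/N\le\sqrt{\Delta-1}$, the same bound holds for $\rho(H^R_0)-E(H_{T_{L,N}})$.

Now take $h_e=m_N(a)-m_N(a+1)$ on the edges from layer $a$ to layer $a+1$, for $0\le a<N$, and $h_e=0$ on horizontal edges. Lemma~\ref{lem:GD} with $\mathcal D=\{1,\dots,d\}$ gives $K(O,h,0)\ge E(H_{T_{L,N}})$. Its expectation in $\rho$ reads
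\[
\frac12\sum_eh_e\cdot Jh_e\le\rho(H^R_0)-E(H_{T_{L,N}}).
\]
As $J\ge1$, this proves $(a)$.

\step{2}{Proof of $(c)$.}
We can write $H^R_\lambda=H_{T_{L,W}}+H_{\rm out}+V$, where $H_{\rm out}$ acts on the other $N-W$ layers and $\|V\|\le CL^{d-1}$. Take the product of a ground state of $H_{T_{L,W}}$ with the restriction of $\rho$ to those other layers. Its energy is at least that of $\rho$, which gives $(c)$.

\step{3}{Layer averages do not fluctuate.}
For fixed $N$, the thermodynamic limit $g(\lambda):=\lim_LL^{1-d}E(H^R_\lambda)$ is a concave function on $\R^{3N}$. Fix a point $\lambda$ where it is differentiable, with $\sum_a|\lambda_a|\le1/N$. Let $Y:=L^{1-d}\sum_zn^\alpha_{(z,a)}$.

Suppose that states $\rho'_L$ have energy $E(H^R_\lambda)+o(L^{d-1})$. Using them as trial states after changing $\lambda^\alpha_a$ by a small amount of either sign, we find $\rho'_L(Y)\to-\partial g/\partial\lambda^\alpha_a$. This applies to $\rho$. It also applies to
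\[
\rho'(A):=\frac{\rho\big((1+Y)A(1+Y)\big)}{\rho\big((1+Y)^2\big)},
\]
whose excess energy is $\rho([Y,[H^R_\lambda,Y]])/(2\rho((1+Y)^2))\le C$, by \eqref{eq:dc} and $\|Y\|\le\frac12$. Hence $\rho'(Y)-\rho(Y)\to0$, so the covariance of $Y$ and $(1+Y)^2$ in $\rho$ tends to zero. The function $(1+t)^2$ has slope at least $1$ on $[-\frac12,\frac12]$, so this covariance is at least the variance of $Y$. We can therefore choose $L\ge N$ such that all $3N$ layer averages have variance at most $1/N$.

\step{4}{Proof of $(b)$.}
Fix $\alpha$ and $I$, and write $\ell=|I|$ and $F_z=M^\alpha_{z,I}$. Let $\psi$ be a real normalized eigenfunction of the graph Laplacian of $(\Z/L\Z)^{d-1}$ with eigenvalue $\ep>0$. Put $B:=\sum_z\psi_zF_z$.

On the horizontal edges $((z,a),(z',a))$ with $a\in I$, take $h^\alpha_e=s(\psi_z-\psi_{z'})/(\ell J_{\alpha\alpha}\ep)$, where $s\in\R$ and the spins are read as in \eqref{eq:unfold}. Let all other components of $h$ vanish. Lemma~\ref{lem:GD} with $\mathcal D=\{1,\dots,d-1\}$ gives
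\[
H^R_\lambda-E(H^R_\lambda)-sB+\frac{s^2}{2\ell J_{\alpha\alpha}\ep}\ge0 .
\]
Multiply on both sides by $1+tB$, apply $\rho$, and expand to second order in $(s,t)$. Since $\rho(B)=0$, we obtain
\[
\frac{t^2}2\rho\big([B,[H^R_\lambda,B]]\big)-2st\,\rho(B^2)+\frac{s^2}{2\ell J_{\alpha\alpha}\ep}\ge0\qquad\text{for all }s,t\in\R.
\]
The double commutator is at most $C/\ell$ by \eqref{eq:dc}. Therefore $\rho(B^2)\le C/(\ell\sqrt\ep)$.

Let $\bar F:=L^{1-d}\sum_zF_z$. Summing over an orthonormal basis of nonconstant eigenfunctions gives
\[
L^{1-d}\sum_z\rho\big((F_z-\bar F)^2\big)\le\frac C\ell\,L^{1-d}\sum_{\ep>0}\ep^{-1/2}\le\frac C\ell ,
\]
because $|p|^{-1}$ is locally integrable in dimension $d-1\ge2$. By Step 3 the variance of $\bar F$ is at most $1/N\le1/\ell$, and $(b)$ follows.
\end{proof}

\section{N\'eel order in states of low energy}\label{sec:neel}

Fix $\Delta\ge1$. A \emph{low-energy sequence} is a sequence of states $\rho_j$ on tori $T_j$, all of whose sides tend to infinity, such that
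\[
\rho_j(H_{T_j})-E(H_{T_j})=o(|T_j|).
\]
No symmetry of $\rho_j$ is assumed. After passing to a subsequence, the limits
\[
G^\alpha(v):=\lim_j\frac1{|T_j|}\sum_x\rho_j(n^\alpha_xn^\alpha_{x+v})=\int e^{ip\cdot v}\,d\nu_\alpha(p),\qquad v\in\Z^d,
\]
exist and define even positive measures $\nu_\alpha$ on $(\R/2\pi\Z)^d$. Set $q_\alpha:=\nu_\alpha(\{0\})$. For every $\ell$,
\begin{equation}\label{eq:atom}
\lim_j\frac1{|T_j|}\sum_{(z,a)\in T_j}\rho_j\big((M^\alpha_{z,[a,a+\ell)})^2\big)=\int\Big|\frac1\ell\sum_{k=0}^{\ell-1}e^{ikp_d}\Big|^2d\nu_\alpha\ge q_\alpha .
\end{equation}

The next result is the bound of Kennedy, Lieb and Shastry \cite{KLS}, extended from exact ground states to low-energy sequences. Estimates of this kind for the isotropic model, in a setting that also uses spin measurements, appear in \cite{MS}. We give a direct proof.

\begin{proposition}\label{prop:neel}
Let $d\ge3$. If $\Delta>1$, then $q_3>\frac1{100}$. If $\Delta=1$, then $q_1+q_2+q_3>\frac3{100}$.
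\end{proposition}

\begin{proof}
Let $dp$ be normalized Lebesgue measure, and set
\[
\gamma:=\frac1d\sum_i\cos p_i,\qquad\ep:=2d(1-\gamma),\qquad\kappa:=2\sum_i(1+\cos p_i)\big(G^1(u_i)+G^2(u_i)\big).
\]

\step{1}{The infrared bound.}
Let $\psi:\Z^d\to\R$ have finite support, and define $f$ by $\hat f=\Delta\,\ep\,\hat\psi$. Set
\[
B:=\sum_xf_xn^3_x=\Delta\sum_{xy}(\psi_x-\psi_y)(n^3_x-n^3_y),\qquad
D:=\Delta\sum_{xy}(\psi_x-\psi_y)^2=\int\frac{|\hat f|^2}{\Delta\ep}\,dp .
\]
Place $k\ge c_\psi|T_j|$ translates of $\psi$ in $T_j$, with supports at mutual distance at least $4$. Let $f_1,\dots,f_k$ and $B_1,\dots,B_k$ be the corresponding functions and operators. For $\theta\in\{\pm1\}^k$ and $s,t\in\R$, Lemma~\ref{lem:GD} gives
\begin{equation}\label{eq:array}
H_{T_j}-st\sum_i\theta_iB_i+\tfrac12ks^2t^2D\ge E(H_{T_j}).
\end{equation}
The self-adjoint operators $V_\theta:=\prod_i2^{-1/2}(\cos tB_i+\theta_i\sin tB_i)$ commute with every $B_i$ and satisfy
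\[
\sum_\theta V_\theta^2=1,\qquad\sum_\theta\theta_iV_\theta^2=\sin2tB_i .
\]
The map $A\mapsto\sum_\theta V_\theta AV_\theta$ is the composition over $i$ of the maps $A\mapsto\frac12\sum_\pm e^{\pm\mathrm itB_i}Ae^{\mp\mathrm itB_i}$. These rotate the spins about the third axis, so
\[
\sum_\theta V_\theta H_{T_j}V_\theta=H_{T_j}+\sum_i\sum_{xy}\Big(1-\cos\big(tf_i(x)+tf_i(y)\big)\Big)\,n^\perp_x\cdot n^\perp_y .
\]

Multiply \eqref{eq:array} on both sides by $V_\theta$, sum over $\theta$, and apply $\rho_j$. Average over all translates of the array, divide by $k$, and let $j\to\infty$. The excess energy of $\rho_j$ disappears in this limit. Dividing by $t^2$ and letting $t\to0$, we find
\[
\frac12\int\kappa|\hat f|^2\,dp-2s\int|\hat f|^2\,d\nu_3+\frac{s^2}2\int\frac{|\hat f|^2}{\Delta\ep}\,dp\ge0\qquad\text{for all }s\in\R .
\]
By uniform approximation of $\hat\psi$, we may replace $|\hat f|^2$ by any even continuous $\varphi\ge0$ that vanishes near $0$. Thus
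\[
\Big(\int\varphi\,d\nu_3\Big)^2\le\frac14\int\kappa\varphi\,dp\int\frac{\varphi}{\Delta\ep}\,dp .
\]
It follows that $\kappa\ge0$, and that $\nu_3$ has a density at most $\sqrt{\kappa/(4\Delta\ep)}$ on $\{p\ne0\}$.

\step{2}{The sum rule.}
Let $c_\alpha:=\frac1d\sum_iG^\alpha(u_i)=\int\gamma\,d\nu_\alpha$. The average of $\kappa$ over permutations of the coordinates of $p$ is $2d(1+\gamma)(c_1+c_2)$. By Step 1 and the concavity of the square root,
\begin{equation}\label{eq:sumrule}
c_3\le q_3+\mathcal I_d\sqrt{\frac{c_1+c_2}{4\Delta}},\qquad\mathcal I_d:=\int\gamma_+\sqrt{\frac{1+\gamma}{1-\gamma}}\,dp .
\end{equation}
We have $\mathcal I_d\le0.355$ by Lemma~\ref{lem:I}. Consequently
\begin{equation}\label{eq:num}
r-\mathcal I_d\sqrt{r/2}\ge\frac1{12}-\frac{0.355}{\sqrt{24}}>\frac1{100}\qquad\text{for all }r\ge\frac1{12}.
\end{equation}
Comparison with the product state in which $n^3_x=\frac12$ for all $x$ gives $c_1+c_2+\Delta c_3\ge\Delta/4$.

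Suppose that $\Delta>1$. A global rotation of $\rho_j$ cannot lower its limiting energy density, so $c_1,c_2\le c_3$. Hence $c_3\ge\Delta/(4(2+\Delta))\ge\frac1{12}$, and \eqref{eq:sumrule} gives $q_3\ge c_3-\mathcal I_d\sqrt{c_3/2}$. We conclude by \eqref{eq:num}.

Suppose that $\Delta=1$. Then \eqref{eq:sumrule} holds with the three components permuted, and $r:=\frac13(c_1+c_2+c_3)\ge\frac1{12}$. Adding the three inequalities and using concavity gives $q_1+q_2+q_3\ge3(r-\mathcal I_d\sqrt{r/2})$. We conclude again by \eqref{eq:num}.
\end{proof}

\section{Absence of a condensate in the bulk}\label{sec:bulk}

Here $\Delta>1$, and we prove Theorem~\ref{thm:bulk}. Reflection positivity plays no role in this section.

\subsection{A random-cluster representation}

We use a Poisson representation of the type introduced in \cite{AN}. Rotate the spins on odd sites by $\pi$ about the second axis. In terms of Pauli matrices, $n^1_x=\frac12\sigma^1_x$ and $n^3_x=\frac12\sigma^3_x$ at every site. Up to an additive constant,
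\[
H_T-\eta\sum_xn^1_x=-\frac12\sum_{xy}Q_{xy}-\frac{\Delta-1}2\sum_{xy}P_{xy}-\frac\eta2\sum_xX_x ,
\]
where
\[
Q_{xy}=\tfrac12(1+\sigma^1_x\sigma^1_y-\sigma^2_x\sigma^2_y+\sigma^3_x\sigma^3_y),\qquad P_{xy}=\tfrac12(1+\sigma^3_x\sigma^3_y),\qquad X_x=1+\sigma^1_x .
\]
In the $\sigma^3$ basis these matrices have entries $0$ and $1$. An entry of $Q$ equals $1$ when the two incoming spins agree and the two outgoing spins agree. An entry of $P$ equals $1$ when all four spins agree. All entries of $X$ equal $1$.

Let $\eta>0$. On the lines $\{x\}\times\R/\beta\Z$, $x\in T$, place independent Poisson marks of three kinds.
\begin{itemize}
\item $Q$-marks, at rate $\frac12$ per edge. Both lines are cut. One rung joins the two lower ends and another joins the two upper ends.
\item $P$-marks, at rate $\frac{\Delta-1}2$ per edge. A rung joins the two lines.
\item $X$-marks, at rate $\frac\eta2$ per site. The line is cut.
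\end{itemize}
Let $\Gamma$ be the resulting graph and $k(\Gamma)$ its number of components. The trace of the time-ordered product of the marks is $2^{k(\Gamma)}$. Let $\PP$ be the Poisson law weighted by $2^{k(\Gamma)}$ and normalized, and let $\langle\cdot\rangle$ be the Gibbs state at inverse temperature $\beta$.

We identify a site $x$ with the point $(x,0)$. Let $\Gamma_x$ be $\Gamma$ cut at $x$, and let $A^+_x,A^-_x$ be the components of $\Gamma_x$ containing the two new endpoints. The point $x$ itself is counted in neither. Put $\chi_x=1$ if $A^+_x\ne A^-_x$, and $\chi_x=0$ otherwise.

For a real function $f$ on sites, write $\sigma(f)=\sum_yf(y)\sigma^3_y$ and $f(A)=\sum_{y\in A}f(y)$. Inserting $X_x$ in the trace cuts the line at $x$. Summing over the signs of the components gives, when $f(x)=0$,
\[
\langle X_x\rangle=\EE\big[2^{\chi_x}\big],\qquad
\langle X_x\,\sigma(f)^2\rangle=\EE\Big[2^{\chi_x}\sum_{A\text{ component of }\Gamma_x}f(A)^2\Big].
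\]
The operator $X_x$ commutes with $\sigma(f)$ and is at most $2$. Therefore
\begin{equation}\label{eq:cut}
\langle\sigma^1_x\rangle=\PP(\chi_x=1),\qquad
\EE\big[\chi_x\,f(A^\pm_x)^2\big]\le\langle\sigma(f)^2\rangle\quad\text{if }f(x)=0 .
\end{equation}

\subsection{Cut points have density zero}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Suppose that $\mu:=-\cE'(0^+)>0$. Then $\cE(0)-\cE(\eta)\ge\mu\eta$ for all $\eta>0$. The finite-volume free energy is concave in $\eta$, with derivative $-\frac12\langle\sigma^1_x\rangle$ per site. By \eqref{eq:cut} we can choose $\eta_j\to0$, $\beta_j\to\infty$ and growing tori such that
\[
\PP_j(\chi_x=1)\ge\mu\qquad\text{for all }x .
\]

\step{1}{Passage to the limit.}
Adding a mark changes $k(\Gamma)$ by at most one. Consider the marks of some given kinds in a bounded region $U$, and let $\mathcal N$ be their number. Conditionally on all other marks, their law has a density with respect to the Poisson law that satisfies
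\begin{equation}\label{eq:fe}
c_U\,2^{-\mathcal N}\le\text{density}\le C_U\,2^{\mathcal N},
\end{equation}
uniformly in $j$. In particular, the probability of an $X$-mark in $U$ tends to zero.

Consider the joint law of the $Q$-marks, the $P$-marks, and the countably many bits $\chi_x$ and $\zeta^\pm_y:=\chi_0\mathbf 1\{y\in A^\pm_0\}$. By \eqref{eq:fe} the local densities are uniformly integrable. So along a subsequence the laws converge on every event that depends on a bounded region and finitely many bits.

From now on $\PP$ is the limit law, $\Gamma$ is the graph built on $\Z^d\times\R$ from the limiting marks, and $\Gamma_x$ and $A^\pm_x$ refer to this graph. The marks are stationary in space and time, and the marks together with $(\chi_x)$ are stationary in space. The bounds \eqref{eq:fe} persist, and $\PP(\chi_0=1)\ge\mu$. We may also assume that $\langle\sigma^3_0\sigma^3_y\rangle_j\to\int e^{ip\cdot y}d\nu$ for a probability measure $\nu$.

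\step{2}{The graph $\Gamma$ has at most two ends.}
This is the argument of Burton and Keane \cite{BK}, and it is where we use $\Delta>1$. For a space-time box $U$, let $\Gamma[U]$ consist of the line segments in $U$ and the rungs between them. We claim that almost surely $\Gamma\setminus\Gamma[U]$ has at most two unbounded components, for every $U$.

Otherwise there is a large fixed box $U$ such that, with positive probability, three unbounded components of $\Gamma\setminus\Gamma[U]$ touch $\Gamma[U]$. This event does not depend on the $P$-marks inside $U$. Condition on all other marks. They cut the lines of $U$ at finitely many distinct times, and at each such time some line of $U$ is left uncut. So $\Gamma[U]$ is connected if every edge inside $U$ carries a $P$-mark in each of the resulting time intervals. By \eqref{eq:fe} this has positive conditional probability.

Thus, with positive probability, $U$ is a trifurcation: $\Gamma[U]$ is connected and touches three unbounded components of its complement. Fill a space-time cube of side $r$ with disjoint translates of $U$. The expected number of trifurcations among them is at least $cr^{d+1}$. Contract each trifurcation to a vertex. The counting lemma of \cite{BK} bounds their number by the number of points where $\Gamma$ leaves the cube, which has expectation $O(r^d)$. This contradiction proves the claim.

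\step{3}{Identification of the limiting bits.}
Almost surely, $\chi_x=1$ implies $A^+_x\ne A^-_x$. Indeed, a path joining the two endpoints at $x$ lies in a bounded region. Under $\PP_j$ such a path forces $\chi_x=0$, unless the region contains an $X$-mark.

If $A^+_x\ne A^-_x$, then both are unbounded. To see this, ignore the $P$-marks and follow the strand from one endpoint: it either reaches the other endpoint or goes to infinity. By Step 2, $A^+_x$ and $A^-_x$ are then the only unbounded components of $\Gamma_x$, and each has one end.

We draw two consequences. First, on $\{\chi_0=1\}$ each site $y\ne0$ lies in $A^+_0$, in $A^-_0$, or in a bounded component of $\Gamma_0$. Each alternative is witnessed in a bounded region, and under $\PP_j$ the witness determines $\zeta^\pm_y$ unless an $X$-mark is present there. Hence $\zeta^\pm_y=\chi_0\mathbf 1\{y\in A^\pm_0\}$ also holds in the limit. Then \eqref{eq:cut} gives, for every finitely supported $f$,
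\begin{equation}\label{eq:cut2}
\big\|\chi_0\,f(A^\pm_0)\big\|_{L^2(\PP)}\le\|\hat f\|_{L^2(\nu)}+|f(0)| .
\end{equation}

Second, every site $x$ with $\chi_x=1$ separates the two ends of the unique unbounded component of $\Gamma$. A simple path joining these ends passes through all such sites. It orders them linearly, in such a way that each one separates its predecessors from its successors.

\step{4}{One side of a cut point has density zero.}
Let $\Lambda_\ell=\{-\ell,\dots,\ell\}^d$ and
\[
\phi^\pm_\ell(y):=\chi_0\,\frac{|A^\pm_0\cap(y+\Lambda_\ell)|}{|\Lambda_\ell|}.
\]
Let $\pi_\ell$ be the uniform probability on $\Lambda_\ell$. Apply \eqref{eq:cut2} to $f=\pi_\ell(\cdot-y)-\pi_{\ell'}$. Since $\hat f(0)=0$, we get
\[
\|\phi^\pm_\ell(y)-\phi^\pm_{\ell'}(0)\|_{L^2(\PP)}\le\delta_\ell+\delta_{\ell'},\qquad
\delta_\ell:=\Big(\int_{p\ne0}|\hat\pi_\ell|^2d\nu\Big)^{1/2}+\frac1{|\Lambda_\ell|}.
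\]
By dominated convergence $\delta_\ell\to0$. So there are random variables $\phi^\pm\in[0,1]$ with
\begin{equation}\label{eq:unif}
\sup_y\|\phi^\pm_\ell(y)-\phi^\pm\|_{L^2(\PP)}\le\delta_\ell .
\end{equation}
On the other hand, by stationarity,
\[
\EE\big[\phi^+_\ell(y)\phi^-_\ell(y)\big]\le\frac1{|\Lambda_\ell|^2}\sum_{v,v'\in\Lambda_\ell}\PP\big(v\text{ and }v'\text{ are connected in }\Gamma\text{ but not in }\Gamma_{-y}\big).
\]
A path from $v$ to $v'$ is bounded, so the right side tends to zero as $|y|\to\infty$ with $\ell$ fixed. With \eqref{eq:unif} this gives $\EE[\phi^+\phi^-]=0$. Hence
\begin{equation}\label{eq:min}
\EE\min\{\phi^+_\ell(0),\phi^-_\ell(0)\}\to0\qquad\text{as }\ell\to\infty .
\end{equation}

\step{5}{Conclusion.}
Let $Z$ be the number of $x\in\Lambda_\ell$ with $\chi_x=1$. By the linear order of Step 3,
\[
\sum_{x\in\Lambda_\ell}\chi_x\min_\pm|A^\pm_x\cap\Lambda_\ell|\ge\sum_{i=1}^Z\min\{i-1,Z-i\}\ge\frac{Z(Z-2)}4 .
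\]
Since $\Lambda_\ell\subset x+\Lambda_{2\ell}$ for $x\in\Lambda_\ell$, stationarity and \eqref{eq:min} show that the left side has expectation $o(|\Lambda_\ell|^2)$. But $Z\le|\Lambda_\ell|$ and $\EE Z^2\ge\mu^2|\Lambda_\ell|^2$. This contradicts $\mu>0$.
\end{proof}

\begin{corollary}\label{cor:bulk}
If $\Delta>1$, every low-energy sequence satisfies $|T_j|^{-1}\sum_x\rho_j(n^\perp_x)\to0$.
\end{corollary}

\begin{proof}
Use $\rho_j$ as a trial state for $H_{T_j}-\eta\sum_xn^1_x$, with $\eta>0$. This gives
\[
\limsup_j\frac1{|T_j|}\sum_x\rho_j(n^1_x)\le\frac{\cE(0)-\cE(\eta)}\eta ,
\]
and the right side tends to zero with $\eta$. By rotation about the third axis, the same bound holds for $-n^1$ and $\pm n^2$.
\end{proof}

\section{The domain wall in infinite volume}\label{sec:wall}

We first transfer the results on low-energy sequences to the profiles $m_N$ of Proposition~\ref{prop:slab}.

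\begin{lemma}\label{lem:window}
Let $d\ge3$. In each statement below, $N>W$ is arbitrary and $I$ is any interval of $W$ layers.
\begin{itemize}
\item[$(i)$] For every $\Delta>1$ there is $W$ such that $\max_{a\in I}|m^3_N(a)|>\frac1{10}$.
\item[$(ii)$] For every $\Delta>1$ and $\delta>0$ there is $W$ such that $\big|\frac1W\sum_{a\in I}m^\perp_N(a)\big|\le\delta$.
\item[$(iii)$] There are $\Delta_1>1$ and $W$, depending only on $d$, such that $\max_{a\in I}|m_N(a)|^2>\frac3{100}$ whenever $1<\Delta<\Delta_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $(i)$ or $(ii)$ fails. For each $W_j=2j$, $j\ge2$, choose $N_j>W_j$ and an interval $I_j$ that violate it. Restrict $\rho_{N_j}$ to $I_j$. By Proposition~\ref{prop:slab}$(c)$, the excess energy per site on $T_{L_j,W_j}$ is at most $C/W_j$. Since $L_j\ge N_j>W_j$, these states form a low-energy sequence. In case $(ii)$ this contradicts Corollary~\ref{cor:bulk}.

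In case $(i)$, Proposition~\ref{prop:slab}$(b)$ gives
\[
\rho_{N_j}\big((M^3_{z,[a,a+\ell)})^2\big)\le\frac1{100}+\frac C\ell\qquad\text{whenever }[a,a+\ell)\subset I_j .
\]
The columns that wrap around $T_{L_j,W_j}$ form a fraction at most $\ell/W_j$ of all columns. So \eqref{eq:atom} yields $q_3\le\frac1{100}+C/\ell$ for every $\ell$, contrary to Proposition~\ref{prop:neel}.

If $(iii)$ fails, we make the same choices with $\Delta_j\to1$. The constants in Proposition~\ref{prop:slab} stay bounded. The Hamiltonians with anisotropies $\Delta_j$ and $1$ differ by at most $C(\Delta_j-1)$ per site, so we obtain a low-energy sequence for $\Delta=1$. Summing the previous estimate over the three components gives $q_1+q_2+q_3\le\frac3{100}$, again contrary to Proposition~\ref{prop:neel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\Delta>1$.

\step{1}{Locating the wall.}
Let $W$ be as in Lemma~\ref{lem:window}$(i)$. Call a layer $a$ \emph{regular} if
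\[
|m^3_N(a'+1)-m^3_N(a')|\le\frac1{20W}\qquad\text{for all }a'\in[a,a+W).
\]
By \eqref{eq:unfold} we have $m^3_N(a+N)=-m^3_N(a)$, so regularity is an $N$-periodic property. By Proposition~\ref{prop:slab}$(a)$, the number of irregular layers in a period is bounded independently of $N$. If $a$ is regular, Lemma~\ref{lem:window}$(i)$ shows that $m^3_N(a)$ and $m^3_N(a+1)$ have the same sign and modulus larger than $\frac1{20}$.

Pass to a subsequence along which the irregular layers in $\Z/N\Z$ form a fixed number of groups of bounded diameter, with mutual distances tending to infinity. Between consecutive groups the sign of $m^3_N$ is constant. This sign is reversed after one period, so it is reversed across at least one group.

Shift by an even number of layers to bring such a group within bounded distance of $0$. If necessary, shift by a further $N$ layers to fix the sign. We obtain $r<\infty$ and $r_N\to\infty$ such that
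\begin{equation}\label{eq:signs}
m^3_N(a)\ge\tfrac1{20},\qquad m^3_N(-a)\le-\tfrac1{20}\qquad\text{for }r\le a\le r_N .
\end{equation}

\step{2}{The limit state.}
Let $\omega$ be a subsequential limit of the shifted states $\rho_N$ on local operators. For local $A$ and large $N$ we have $\rho_N(A^*[H^R_\lambda,A])\ge0$ and $\|[H^R_\lambda,A]-[H,A]\|\le C_A/N$. So $\omega$ is a ground state. Part $(i)$ follows from \eqref{eq:signs}, and part $(ii)$ from Proposition~\ref{prop:slab}$(b)$. Proposition~\ref{prop:slab}$(a)$ gives
\begin{equation}\label{eq:dir}
\sum_{a\in\Z}|m(a+1)-m(a)|^2\le C\sqrt{\Delta-1}.
\end{equation}
In particular $m(a+1)-m(a)\to0$ as $|a|\to\infty$. Combined with Lemma~\ref{lem:window}$(ii)$, this gives $\limsup_{|a|\to\infty}|m^\perp(a)|\le\delta$ for every $\delta>0$. This proves $(iii)$.

\step{3}{The condensate.}
Let $\Delta<\min\{\Delta_1,2\}$, and now let $W$ be as in Lemma~\ref{lem:window}$(iii)$. Every layer is within distance $W$ of a layer where $|m|\ge\sqrt3/10$. By \eqref{eq:dir},
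\[
|m(a)|\ge\frac{\sqrt3}{10}-C\sqrt W(\Delta-1)^{1/4}\ge\frac18\qquad\text{for all }a\in\Z,
\]
provided that $\Delta<\Delta_0$ for a suitable $\Delta_0=\Delta_0(d)$.

By $(i)$ there are layers $a_-<a_+$ with $m^3(a_-)\le-\frac1{20}$ and $m^3(a_+)\ge\frac1{20}$, and with $|m^3|<\frac1{20}$ strictly between them. On the layers strictly between them,
\[
|m^\perp|^2\ge\frac1{64}-\frac1{400}>\frac1{100}.
\]
Finally, \eqref{eq:dir} and the Cauchy--Schwarz inequality give $\frac1{100}\le C(a_+-a_-)\sqrt{\Delta-1}$. After decreasing $\Delta_0$, we get $a_+-a_--1\ge c(\Delta-1)^{-1/2}$. This proves $(iv)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odlro}]
Let a bar denote the average over $\Lambda$. The quantity in question is $\omega(\bar b^*\bar b)$. If $\Lambda$ lies in layer $a$, it is at least $|\omega(\bar b)|^2=|m^\perp(a)|^2\ge\frac1{100}$. If $\Lambda=\{-r,\dots,r\}^d$, then $\bar n$ is an average of the $M_{z,[-r,r]}$. Theorem~\ref{thm:main}$(ii)$ gives
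\[
\omega(\bar b^*\bar b)\le2\,\omega\big((\bar n^1)^2+(\bar n^2)^2\big)\le2\Big|\frac1{2r+1}\sum_{|a|\le r}m^\perp(a)\Big|^2+\frac Cr ,
\]
which tends to zero by Theorem~\ref{thm:main}$(iii)$.
\end{proof}

\appendix
\section{Two known results}

The first is Gaussian domination. We repeat the standard argument of \cite{DLS,FILS,KLS} to show that it allows the matrices $O_e$ and all three spin components at once.

\begin{proof}[Proof of Lemma~\ref{lem:GD}]
Since $(n^\alpha_x)^2=\frac14$, the operator \eqref{eq:K} equals
\[
\frac12\sum_{e=(x,y)}\big|J^{1/2}(n_x-O_en_y-h_e)\big|^2-\sum_x\lambda_x\cdot n_x
\]
up to a constant independent of the data. Vary the data on the edges with direction in $\mathcal D$. The lowest eigenvalue tends to $+\infty$ with $|h|$, so it has a minimizer. Choose a minimizer with as many trivial edges as possible, and suppose that some edge with direction in $\mathcal D$ is not trivial.

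Let $\vartheta$ be the reflection of $T$ in the pair of hyperplanes that bisects this edge. It exchanges the two sublattices. The triple $-S$ is unitarily equivalent to the complex conjugate triple $\overline S$. So we can identify the Hilbert spaces of the two halves in such a way that $n_{\vartheta x}=\overline{n_x}$. Expanding the squares on the bisected edges,
\[
K=A\otimes1+1\otimes\overline{A'}-\sum_lC_l\otimes\overline{C'_l}
\]
with self-adjoint $A,A',C_l,C'_l$. Let $K_1$ be obtained by replacing $(A',C')$ with $(A,C)$, and $K_2$ by the opposite replacement.

The Lie product formula writes $\Tr e^{-\beta K}$ as a limit of sums $\sum_\iota\Tr W_\iota\,\overline{\Tr W'_\iota}$, where $W_\iota$ is built from $(A,C)$ and $W'_\iota$ is built in the same way from $(A',C')$. The Cauchy--Schwarz inequality gives $(\Tr e^{-\beta K})^2\le\Tr e^{-\beta K_1}\Tr e^{-\beta K_2}$. Letting $\beta\to\infty$, we get $E(K)\ge\frac12(E(K_1)+E(K_2))$.

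The operators $K_1$ and $K_2$ are again of the form \eqref{eq:K}. In each, the data of one half are reflected onto the other half, and all bisected edges are trivial. The field and the data in directions outside $\mathcal D$ are unchanged. So both are minimizers, and one of them has more trivial edges than $K$. This is a contradiction.
\end{proof}

The second is the size of the integral in \eqref{eq:sumrule}. It is our only numerical input.

\begin{lemma}\label{lem:I}
For every $d\ge3$ we have $\mathcal I_d\le\mathcal I_3\le0.355$.
\end{lemma}

\begin{proof}
The value $\mathcal I_3\approx0.350$ is computed in \cite{KLS,KLS2}; see also \cite{Ue}. The function $t\mapsto t_+\sqrt{(1+t)/(1-t)}$ is convex on $(-1,1)$. In dimension $d$, $\gamma$ is the average of the corresponding three-dimensional expressions over all triples of coordinates. Jensen's inequality gives $\mathcal I_d\le\mathcal I_3$.
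\end{proof}

\begin{thebibliography}{BKKPS05}

\bibitem[AN94]{AN} M.~Aizenman and B.~Nachtergaele. Geometric aspects of quantum spin states. \emph{Comm. Math. Phys.}, 164:17--63, 1994.

\bibitem[ASW95]{ASW} F.~C. Alcaraz, S.~R. Salinas, and W.~F. Wreszinski. Anisotropic ferromagnetic quantum domains. \emph{Phys. Rev. Lett.}, 75:930--933, 1995.

\bibitem[BCF97]{BCF} C.~Borgs, J.~T. Chayes, and J.~Fr\"ohlich. Dobrushin states in quantum lattice systems. \emph{Comm. Math. Phys.}, 189:591--619, 1997.

\bibitem[BK89]{BK} R.~M. Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.}, 121:501--505, 1989.

\bibitem[BKKPS05]{BKKPS} E.~Burovski, E.~Kozik, A.~Kuklov, N.~Prokof'ev, and B.~Svistunov. Superfluid interfaces in quantum solids. \emph{Phys. Rev. Lett.}, 94:165301, 2005.

\bibitem[DK03]{DK} N.~Datta and T.~Kennedy. Instability of interfaces in the antiferromagnetic XXZ chain at zero temperature. \emph{Comm. Math. Phys.}, 236:477--511, 2003.

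\bibitem[DLS78]{DLS} F.~J. Dyson, E.~H. Lieb, and B.~Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.}, 18:335--383, 1978.

\bibitem[FILS78]{FILS} J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon. Phase transitions and reflection positivity.~I. \emph{Comm. Math. Phys.}, 62:1--34, 1978.

\bibitem[FW83]{FW} D.~S. Fisher and J.~D. Weeks. Shape of crystals at low temperatures: absence of quantum roughening. \emph{Phys. Rev. Lett.}, 50:1077--1080, 1983.

\bibitem[JL26]{JL} J.~Jiang and S.~Lang. No roughening transition for the Ising model on $\Z^d$ with $d\ge4$. Preprint, arXiv:2611.27805, 2026.

\bibitem[KK88]{KK} K.~Kubo and T.~Kishi. Existence of long-range order in the XXZ model. \emph{Phys. Rev. Lett.}, 61:2585--2587, 1988.

\bibitem[KLS88a]{KLS} T.~Kennedy, E.~H. Lieb, and B.~S. Shastry. Existence of N\'eel order in some spin-$\frac12$ Heisenberg antiferromagnets. \emph{J. Stat. Phys.}, 53:1019--1030, 1988.

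\bibitem[KLS88b]{KLS2} T.~Kennedy, E.~H. Lieb, and B.~S. Shastry. The XY model has long-range order for all spins and all dimensions greater than one. \emph{Phys. Rev. Lett.}, 61:2582--2584, 1988.

\bibitem[MS26]{MS} A.~Mishra and A.~Senthilkumar. N\'eel order at strong coupling in the half-filled Hubbard model. Preprint, arXiv:2612.23527, 2026.

\bibitem[Nac00]{Na} B.~Nachtergaele. Interfaces and droplets in quantum lattice models. arXiv:math-ph/0009027, 2000.

\bibitem[SCPS07]{SCPS} \c{S}.~G. S\"oyler, B.~Capogrosso-Sansone, N.~V. Prokof'ev, and B.~V. Svistunov. Superfluid-insulator and roughening transitions in domain walls. \emph{Phys. Rev. A}, 76:043628, 2007.

\bibitem[SV07]{SV} S.~Shlosman and Y.~Vignaud. Dobrushin interfaces via reflection positivity. \emph{Comm. Math. Phys.}, 276:827--861, 2007.

\bibitem[Uel13]{Ue} D.~Ueltschi. Random loop representations for quantum spin systems. \emph{J. Math. Phys.}, 54:083301, 2013.

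\end{thebibliography}

\end{document}
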